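\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\def\Gal{\operatorname{Gal}}
\def\GL{\operatorname{GL}}
\def\SO{\operatorname{SO}}
\def\Ind{\operatorname{Ind}}
\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\o{{\mathfrak o}}
\def\p{{\mathfrak p}}

\title{Gamma factors for arbitrary representations of the $L$-group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that local gamma factors are determined by the global functional equation. For a quasi-split group over a number field, two continuous systems of gamma factors for the same $L$-function differ, on tempered generic representations and at every place, by a function of $s$ times the value of the central character at one rational point. For products of Weil restrictions of general linear groups and any representation of the $L$-group, gamma factors which satisfy the functional equation over all number fields, for cusp forms and Eisenstein series, are the Artin factors up to the same ambiguity. No stability property and no ramified or archimedean computation is assumed.
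\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Let $E$ be an \'etale cubic algebra over a local field of characteristic zero. Chen \cite{Chen} compared the gamma factor of a generic representation $\Pi$ of $\GL_2(E)$, defined by the triple product zeta integral, with the Artin factor of the Asai cube representation. His result is
\begin{equation}\label{E:chen}
\gamma_{\rm PSR}(s,{\rm As}\,\Pi,\psi)=\omega_\Pi(\Delta)\,|\Delta|^{2s-1}\,\omega_{\mathbb K}(-1)\,\gamma(s,{\rm As}\,\Pi,\psi),
\end{equation}
where $\Delta$ is a discriminant of $E$ and $\omega_{\mathbb K}$ is the corresponding quadratic character. Identities of this kind have usually been proved for one $L$-function and one construction at a time. We show that the global functional equation forces them in general.

Let $G$ be a quasi-split connected reductive group over a number field $F$, with center $Z$ and Borel subgroup $B=TN$. Fix a generic character $\psi$ of $N(F)\backslash N(\A)$. Let $\mathcal A$ be the set of unitary cuspidal representations of $G(\A)$ with a non-zero $\psi$-Whittaker coefficient. For each place $v$, let $X_v$ be the set consisting of the tempered $\psi_v$-generic representations of $G(F_v)$ and the local components of members of $\mathcal A$, with the Fell topology. Let $\mathcal M^\times$ be the group of non-zero meromorphic functions of $s\in\C$. Convergence in $\mathcal M^\times$ means convergence for almost every $s$. We call $c:X_v\to\mathcal M^\times$ \emph{continuous} if $c(\pi_j)\to c(\pi)$ whenever $\pi_j\to\pi$ and $\pi$ is tempered.

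Let $r$ be a finite-dimensional representation of ${}^LG$. A \emph{system of gamma factors} for $r$ is a family of continuous maps $\gamma_v:X_v\to\mathcal M^\times$ with two properties. First, for almost all $v$,
\begin{equation}\label{E:unr}
\gamma_v(s,\pi_v)=L(1-s,\pi_v,r^\vee)L(s,\pi_v,r)^{-1}\quad\mbox{for all unramified }\pi_v.
\end{equation}
Second, for $\pi\in\mathcal A$ and large finite $S$, the partial $L$-functions are meromorphic and
\begin{equation}\label{E:fe}
L^S(s,\pi,r)=\prod_{v\in S}\gamma_v(s,\pi_v)\cdot L^S(1-s,\pi,r^\vee).
\end{equation}

\begin{thm}\label{T:1}
Let $(\gamma_v)$ and $(\gamma'_v)$ be two systems of gamma factors for $r$. There exist $z\in Z(F)$ and $\kappa_v\in\mathcal M^\times$, almost all equal to $1$ and with product $1$, such that
\[
\gamma'_v(s,\pi)=\kappa_v(s)\,\omega_\pi(z)\,\gamma_v(s,\pi)
\]
for every place $v$ and every tempered $\pi\in X_v$. Here $\omega_\pi$ is the central character of $\pi$.
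\end{thm}

\begin{rmk}
Continuity holds for factors which vary meromorphically in families of induced representations. In particular, the Langlands--Shahidi factors \cite[Theorem 3.5]{Sha90} form a system. Suppose that an integral representation of a Langlands--Shahidi $L$-function gives gamma factors with this property. By Theorem \ref{T:1} they agree with Shahidi's factors up to $\kappa_v\omega_\pi(z)$, including at archimedean places and at places where $G$ ramifies. The discrepancy in (\ref{E:chen}) has exactly this form, with $z=\Delta$. The theorem does not give the values of $z$ and $\kappa_v$. They can be found by a computation at one place for $z$, and with one representation for each $\kappa_v$.
\end{rmk}

Our second result identifies the factors. Let a finite group $\Gamma$ act on a finite set $I$, let $n_i$ ($i\in I$) be positive integers which are constant on orbits, and let $r$ be an algebraic representation of
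\[
\mathcal G=\prod_{i\in I}\GL_{n_i}(\C)\rtimes\Gamma .
\]
For a field $k$, a continuous homomorphism $\iota:\Gal(\bar k/k)\to\Gamma$ defines a group $G_\iota=\prod_j{\rm R}_{k_j/k}\GL_{n_j}$, with one factor for each Galois orbit in $I$. If $k$ is local, the local Langlands correspondence attaches to an irreducible representation $\pi$ of $G_\iota(k)$ a parameter $\phi_\pi:W_k'\to\mathcal G$ lifting $\iota$. The Asai cube is the case $\mathcal G=\GL_2(\C)^3\rtimes S_3$ with $r$ the triple tensor product.

\begin{thm}\label{T:2}
Suppose that $\gamma(s,\pi)\in\mathcal M^\times$ is given for all local fields $k$ of characteristic zero, all $\iota$, and all irreducible generic representations $\pi$ of $G_\iota(k)$, and that it depends only on the isomorphism class of $(k,\iota,\pi)$. Assume the following.
\begin{enumerate}
\item For archimedean $k$, it is continuous on the unitary principal series. For non-archimedean $k$, its values on the generic constituents of the representations induced from the unramified twists $\sigma_\lambda$ of a supercuspidal representation $\sigma$ are the specializations of one meromorphic function of $(s,\lambda)$.
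\item For every number field $F$ and every $\iota$ over $F$, there are $\kappa_v\in\mathcal M^\times$ and central elements $z_v\in G_\iota(F_v)$ such that $\gamma_v=\kappa_v\omega_{\pi_v}(z_v)\gamma$ satisfies (\ref{E:unr}) for almost all $v$, and satisfies (\ref{E:fe}) whenever each factor of $\pi$ is an isobaric sum of unitary cuspidal representations.
\end{enumerate}
Then for every non-archimedean $k$, every $\iota$, and every non-trivial additive character $\psi$ of $k$, there are $\kappa\in\mathcal M^\times$ and a central element $z\in G_\iota(k)$ such that
\[
\gamma(s,\pi)=\kappa(s)\,\omega_\pi(z)\,\gamma(s,r\circ\phi_\pi,\psi)
\]
for all irreducible generic representations $\pi$ of $G_\iota(k)$.
\end{thm}

\begin{corollary}\label{C:1}
Let $r$ be the exterior cube of $\GL_6$, $\GL_7$ or $\GL_8$, or the tensor product for $\GL_2\times\GL_2\times\GL_n$, or for $\GL_2\times\GL_3\times\GL_n$ with $n\leq5$. Over a $p$-adic field, the Langlands--Shahidi $\gamma$-factor of every generic $\pi$ equals $\gamma(s,r\circ\phi_\pi,\psi)$. For tempered $\pi$, the $L$-factors and $\varepsilon$-factors also agree.
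\end{corollary}

\begin{rmk}
For the exterior and symmetric squares, Henniart \cite{Hen10} proved the equality up to a root of unity. Cogdell, Shahidi and Tsai \cite{CST} removed the root of unity by proving stability under highly ramified twists; see also \cite{Hen23}. The Asai factors are treated in \cite{Shank,BP1}, and the Asai cube in \cite{HL,Chen}. Shahidi \cite{Sha12} proposed an axiomatic approach for general $r$ in which stability is one of the axioms. Deng and She \cite{DS} recently proved stability for the exterior cube of $\GL_6$. For positive characteristic, see \cite{GL}.

We do not prove any new case of the functional equation (\ref{E:fe}) for all $\pi$, nor the functorial transfer for the Asai cube. Theorem \ref{T:2} says that, for any $r$, a proof of the functional equation in the stated form also settles the comparison with the Artin factors.
\end{rmk}

The proof of Theorem \ref{T:2} needs a supply of automorphic representations for which the functional equation with Artin factors is known for all $r$. We obtain it from the following auxiliary result.

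\begin{thm}\label{T:3}
Let $L/F$ be a solvable Galois extension of totally real fields and $\rho$ an irreducible $n$-dimensional complex representation of $\Gal(L/F)$. There is a cuspidal representation $\pi$ of $\GL_n(\A)$ such that $\pi_v$ has parameter $\rho_v$ at every place $v$.
\end{thm}

Earlier cases include those of Langlands and Tunnell in dimension two, of Arthur and Clozel \cite{AC} for nilpotent groups, and of Wang \cite{Wang} in dimension three. These hold over all number fields. We do not use the recent preprints on Artin holomorphy, for which see \cite{Liu}.

\subsection{An outline of the proof}
The quotient of two systems is a family of local invariants with product $1$. In \S\,\ref{S:product} we approximate any two tempered representations with the same central character by cusp forms which have \emph{identical} components at the one auxiliary ramified place. Thus the invariants depend only on central characters. Chevalley's congruence subgroup theorem then solves the remaining abelian problem. The globalization refines the Poincar\'e series arguments of \cite[Proposition 5.1]{Sha90} and \cite[Appendix A]{ILM}; the latter follows Sakellaridis and Venkatesh.

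In \S\,\ref{S:converse} we prove a converse theorem whose twists come from generic cusp forms on $\SO_{2n+1}$ with discrete series at infinity. Applied to Poincar\'e series, the functional equations show that a certain distribution on an $n$-dimensional vector space is concentrated at the rational points. Its mass at the origin is an automorphic function on $\GL_n$. The idea of proving a converse theorem by averaging over a family goes back to Venkatesh \cite{Ven}. Our twists have Galois representations, so they admit non-normal solvable base change by an argument of Harris \cite{Har}. This gives Theorem \ref{T:3} in \S\,\ref{S:artin}.

For Theorem \ref{T:2}, let $\delta$ be the normalized quotient of $\gamma$ by the Artin factor. Comparing the product formulas over two fields of the same degree, we find that restricting a parameter to an extension of degree $d$ raises $\delta$ to the power $d$. This reduces the theorem to parameters whose image has prime power order. These have monomial globalizations which are principal series at all other places.

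\subsection{Notation}
We write $\A$ for the adeles of $F$, and $F_S$ and $\A^S$ for the parts at and away from $S$. At a finite place $v$ we have the ring of integers $\o_v$, its maximal ideal $\p_v$, and the residue cardinality $q_v$. Absolute values are normalized so that the product formula holds. The height of $x\in F^m$ is $\prod_v\max\{1,|x|_v\}$. The height of a rational subspace is the product of the local norms of its Pl\"ucker vector. We write $\|g\|$ for the usual adelic height on a linear group. Artin factors are those of \cite{Tate}.

\section{Product formulas}\label{S:product}

\subsection{Globalization}
Let $G$ and $\psi$ be as in Theorem \ref{T:1}.

\begin{lemma}\label{L:glob}
Let $\omega$ be a unitary character of $Z(F)\backslash Z(\A)$. Let $S$ be a finite set containing the archimedean places and the places where $G$, $\psi$ or $\omega$ ramifies. There are places $u_j\notin S$ and supercuspidal representations $\theta_j$ of $G(F_{u_j})$ with the following property. For every tempered $\psi$-generic representation $\pi_S$ of $G(F_S)$ with central character $\omega_S$, there are $\Pi_j\in\mathcal A$ for $j$ large, unramified outside $S\cup\{u_j\}$, such that
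\[
\Pi_{j,u_j}\simeq\theta_j,\qquad \Pi_{j,S}\longrightarrow\pi_S .
\]
\end{lemma}

\begin{proof}
Let $u=u_j$ run through places where $G$ splits, with $q_u$ large and tending to infinity. Let $K'_u$ be the hyperspecial subgroup generated by $T(\o_u)$ and the root groups $N_\alpha(\p_u^{-{\rm ht}(\alpha)})$. Then $\psi_u$ induces a generic character for the reductive quotient of $K'_u$. Choose an irreducible cuspidal representation $\sigma_u$ of this quotient which is generic for that character and trivial on the center. For example, take a constituent of the pullback of a Deligne--Lusztig representation of the adjoint group, attached to a character in general position of a Coxeter torus. The compact induction $\theta_j$ of $\omega_u\sigma_u$ from $Z(F_u)K'_u$ is irreducible and supercuspidal. The Bessel function of $\sigma_u$ extends to an $\omega_u\psi_u$-equivariant function $W_u$ supported on $Z(F_u)N(F_u)K'_u$, which generates $\theta_j$. For $v\notin S\cup\{u\}$, let $W_v$ be the right $G(\o_v)$-invariant, $\omega_v\psi_v$-equivariant function supported on $Z(F_v)N(F_v)G(\o_v)$ with $W_v(1)=1$.

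For $f\in C_c^\infty(Z(F_S)N(F_S)\backslash G(F_S),\omega\psi)$ put $f_j=f\otimes\bigotimes_{v\notin S}W_v$ and
\[
P_jf(g)=\sum_{\gamma\in Z(F)N(F)\backslash G(F)}f_j(\gamma g).
\]
This function is compactly supported modulo $Z(\A)G(F)$, and it is cuspidal because of $W_u$. Given $f$ and $f'$, we claim that for large $j$
\begin{equation}\label{E:isometry}
\langle P_jf,P_jf'\rangle=a_j\langle f,f'\rangle,
\end{equation}
where $a_j>0$ is independent of $f$ and $f'$.

After unfolding, the left side is the sum over $\gamma$ of the integrals of $f_j(\gamma g)\overline{f'_j(g)}$. Let $y_0$ be a rational generator of the line $\wedge^{\dim N}{\rm Lie}(N)$ in $\wedge^{\dim N}{\rm Lie}(G)$. Use fixed norms away from $u$, and at $u$ use the norm defined by the Lie algebra of $K'_u$, scaled so that $\|y_0\|_u=1$. Suppose that the integrand is non-zero, and write $g=zn\kappa$, with $\kappa$ in a fixed compact set at $S$ and in the chosen compact subgroups elsewhere. Then $y=n^{-1}\gamma^{-1}y_0$ has adelic norm $O(1)$, uniformly in $u$. Let $\gamma^{-1}$ lie in the Bruhat cell of $w$. The coordinate of $y$ along $wy_0$ lies in $F^\times$, and $\|wy_0\|_u\geq q_u$ if $w\neq1$. The product formula then gives $\|y\|\gg q_u$. So for large $j$ only $\gamma\in B(F)$ occurs. The stabilizer of $\psi$ in $T(F)$ is $Z(F)$, so only $\gamma=1$ contributes. This proves (\ref{E:isometry}).

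The image of $P_j$ generates a Hilbert sum of members of $\mathcal A$, each with component $\theta_j$ at $u_j$ and unramified outside $S\cup\{u_j\}$. Let $Y_j$ be the set of their components at $S$. The map $P_j$ commutes with $G(F_S)$. Hence (\ref{E:isometry}) shows that $L^2(Z(F_S)N(F_S)\backslash G(F_S),\omega\psi)$ is weakly contained in $\bigcup_{j\in J}Y_j$ for every infinite set $J$. By the Whittaker--Plancherel theorem (see \cite[\S\,2.14]{BP2}), this space weakly contains $\pi_S$. Therefore each neighborhood of $\pi_S$ meets $Y_j$ for all large $j$. Since the Fell topology is second countable, the lemma follows.
\end{proof}

\subsection{The abelian case}

\begin{lemma}\label{L:abelian}
Let $Z$ be a group of multiplicative type over $F$. For each $v$, let $c_v$ be a sequentially continuous map from the unitary characters of $Z(F_v)$ to $\mathcal M^\times$. Assume that $c_v=1$ on unramified characters for almost all $v$, and that $\prod_vc_v(\omega_v)=1$ for every unitary character $\omega$ of $Z(F)\backslash Z(\A)$. Then there is $z\in Z(F)$ with $c_v(\chi)=c_v(1)\chi(z)$ for all $v$ and $\chi$.
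\end{lemma}

\begin{proof}
Since $\prod_vc_v(1)=1$, we may assume $c_v(1)=1$ for all $v$. Write $c_U=\prod_{v\in U}c_v$. Let $S$ be a large finite set of places, and put $K^S=\prod_{v\notin S}Z(\o_v)$. The group $\Lambda$ of $S$-units of $Z(F)$ is finitely generated and discrete in $Z(F_S)$. Let $\mathfrak X$ be the dual of $Z(\A)/Z(F)K^S$. Its restrictions to $Z(F_S)$ are exactly the characters trivial on $\Lambda$. If $U$ is finite and disjoint from $S$, then $\mathfrak X$ has dense image in the group of unramified unitary characters of $Z(F_U)$, because the dual map is injective.

Let $\Xi$ be the group of unitary characters of $Z(F_S)$ whose restriction to $\Lambda$ has finite order. It is dense in the dual of $Z(F_S)$. Embed $Z$ in an induced torus. By Chevalley's theorem \cite{Chev}, every subgroup of finite index in $\Lambda$ contains a congruence subgroup whose modulus avoids any given finite set of places. So every $\xi\in\Xi$ is the $S$-component of an automorphic character which is unramified outside $S\cup U$, where $U$ can be chosen to avoid any given finite set.

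Choose two such characters $\omega,\omega'$ for the same $\xi$, with disjoint sets $U,U'$. For $\eta\in\mathfrak X$ we have
\[
c_U(\omega_U\eta_U)=c_S(\xi\eta_S)^{-1}=c_{U'}(\omega'_{U'}\eta_{U'}).
\]
Let $\eta_U$ tend to a given unramified character $\nu$ while $\eta_{U'}$ tends to $1$. We obtain
\begin{equation}\label{E:nu}
c_U(\omega_U\nu)=c_S(\xi)^{-1}\quad\mbox{for all unramified unitary }\nu .
\end{equation}
In particular $c_S(\xi)$ depends only on $\xi|_\Lambda$.

Next take $\xi,\xi'\in\Xi$, with extensions $\omega,\omega'$ whose sets $U,U'$ are disjoint. The product formula for $\omega\omega'$ and (\ref{E:nu}) give $c_S(\xi\xi')=c_S(\xi)c_S(\xi')$. Thus $c_S$ takes constant values on $\Xi$, which are roots of unity. By continuity, $c_S$ is a continuous character of the dual of $\Lambda$, so it is evaluation at some $z\in\Lambda$. This element does not change when $S$ is enlarged.
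\end{proof}

\section{A converse theorem}\label{S:converse}

\subsection{Preliminaries}\label{SS:prelim}
In this section $F$ is totally real, $n\geq2$, and $\psi$ is a non-trivial character of $\A/F$. Let $G=\SO(V\oplus Fe\oplus V^-)$ be split, where $V$ and $V^-$ are dual isotropic spaces of dimension $n$, orthogonal to $e$. Let $H\simeq\SO_{2n}$ be the stabilizer of $e$. Let $P=MN_P$ and $P^-=MN_P^-$ be the stabilizers of $V$ and $V^-$, where $M=\GL(V)=\GL_n$. Write $P_H=P\cap H=MU$ and $P_H^-=P^-\cap H=MU^-$. For $p\in P$ put
\[
x(p)=pe-e\in V,
\]
so that $P_H$ is defined by $x=0$. Let ${\bf n}:V\to N_P$ be the $M$-equivariant section of this map. Let $N=N_MN_P$ be the standard maximal unipotent subgroup and $N_H=N\cap H$. Let $\psi_N$ be the standard generic character, with $\psi_N({\bf n}(x))=\psi(x_n)$. For an Iwasawa decomposition $h=um\kappa$ in $H$, put $d(h)=|\det m|$. Fix $w\in G(F)$ which exchanges $V$ and $V^-$ and preserves $N_M$ with its character. Then $we=\pm e$.

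By \cite{CKPSS,JiSo1,JiSo2}, a generic cuspidal representation $\tau$ of $G(\A)$ has a transfer $\sigma$ to $\GL_{2n}(\A)$ which preserves archimedean parameters and all twisted local gamma factors. The component $\sigma_v$ depends only on $\tau_v$, and $\tau_v$ is tempered if $\sigma_v$ is. At each finite place, some generic supercuspidal $\tau_v$ has supercuspidal transfer.

Fix a finite place $v_1$ and such a representation $\tau_{v_1}$. Let $S_0$ consist of $v_1$ and the real places. Let $\mathcal T$ be the set of generic cuspidal $\tau$ with this component at $v_1$ and with discrete series at all real places. For $\tau\in\mathcal T$, the transfer $\sigma$ is cuspidal, self-dual and regular algebraic. Hence it is tempered at every place \cite{Car}.

Let $\rho$ be an $n$-dimensional Artin representation over $F$, and let $\Pi_v$ be the tempered representation of $\GL_n(F_v)$ with parameter $\rho_v$. Define $L^{S_0}(s,\sigma\times\rho)$ as the product of the Artin factors at all $v\notin S_0$. Put $\gamma_0(s)=\prod_{v\in S_0}\gamma(s,\sigma_v\times\rho_v,\psi_v)$. This function depends only on $\tau_{S_0}$ and $\rho$, and it is holomorphic for ${\rm Re}(s)<1$. The expected functional equation is
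\begin{equation}\label{E:twist}
L^{S_0}(s,\sigma\times\rho)=\gamma_0(s)\prod_{v\notin S_0}\varepsilon(s,\sigma_v\times\rho_v,\psi_v)\cdot L^{S_0}(1-s,\sigma\times\rho^\vee).
\end{equation}

\begin{prop}\label{P:converse}
Assume that, for all $\tau\in\mathcal T$, the function $L^{S_0}(s,\sigma\times\rho)$ is entire of order at most one and satisfies (\ref{E:twist}). Assume also that $\rho_{v_0}=\chi^{\oplus n}$ at some odd place $v_0\notin S_0$, where $\chi$ is tamely ramified and $\chi^2$ is ramified. Then there is an isobaric sum $\pi$ of unitary cuspidal representations with $\pi_v\simeq\Pi_v$ for almost all $v$. If $\pi$ is cuspidal, then $\pi_v\simeq\Pi_v$ for all $v\notin S_0\cup\{v_0\}$.
\end{prop}

The proof occupies the rest of this section.

\subsection{Local zeta integrals}
Let $v\notin S_0$. We consider $\Pi_v$-valued sections $f_s$ of
\[
I(s,\Pi_v)=\Ind_{P_H(F_v)}^{H(F_v)}(\Pi_v|\det|^{s-1/2})
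\]
which are rational in $q_v^{-s}$. In scalar-valued integrals we compose them with a $\psi_N^{-1}$-Whittaker functional $\lambda_v$ of $\Pi_v$, which we omit from the notation. For a Whittaker function $W$ of a tempered generic $\tau_v$, put
\[
Z(W,f_s)=\int_{N_H(F_v)\backslash H(F_v)}W(h)f_s(h)\,dh,\qquad W^w(g)=W(gw).
\]
We use the following results of \cite[Part B]{GPSR} and \cite{Sou1,Sou2,Kap}; a summary is in \cite[\S\,4]{Cheng}. The integral is rational in $q_v^{-s}$, and
\begin{equation}\label{E:lfe}
Z(W^w,f_s^*)=\gamma(s,\sigma_v\times\rho_v,\psi_v)Z(W,f_s).
\end{equation}
Here $f_s^*\in I(1-s,\Pi_v^\vee)$ is the intertwining integral $\int_{U^-}f_s(uw^{-1}hw)\,du$ multiplied by a normalizing factor independent of $\tau_v$. For almost all $v$, let $f_s^\circ$ be the spherical section with $\lambda_v(f^\circ_s(1))=L(2s,\wedge^2\rho_v)$. Then $(f_s^\circ)^*$ is the analogous section of $I(1-s,\Pi_v^\vee)$, and $Z(W^\circ,f_s^\circ)=L(s,\sigma_v\times\rho_v)$ for the normalized spherical $W^\circ$.

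Call $f_s$ \emph{good} if $f_s$ is holomorphic for ${\rm Re}(s)>0$ and $f_s^*$ is holomorphic for ${\rm Re}(s)<1$. The section $f_s^\circ$ is good, and every section becomes good after multiplication by a non-zero polynomial in $q_v^{-s}$. By the standard bounds for tempered Whittaker functions, the integrand of $Z(W,f_s)$ on the diagonal torus is $O(|\det t|^{{\rm Re}(s)})$ up to powers of logarithms, and is supported on $|t_1|\ll\cdots\ll|t_n|\ll1$. So for good $f_s$, the function $Z(W,f_s)$ is holomorphic for ${\rm Re}(s)>0$, and $Z(W^w,f_s^*)$ is holomorphic for ${\rm Re}(s)<1$. By (\ref{E:lfe}),
\begin{equation}\label{E:entire}
Z(W,f_s)\,L(s,\sigma_v\times\rho_v)^{-1}\in\C[q_v^s,q_v^{-s}].
\end{equation}

Now let $v=v_0$, and drop $v_0$ from the notation. Let $\xi\in\Pi$ be a non-zero vector on which $M(\o)$ acts by $\chi\circ\det$. For odd $l\geq1$, let $f_s^{(l)}$ be the section supported on $P_HU^-(\p^l)$ and equal to $\xi$ on $U^-(\p^l)$. Up to a monomial in $q^{-s}$, it is the translate of $f_s^{(1)}$ by a scalar in $M$ of valuation $\pm(l-1)/2$. Hence one polynomial makes all the $f_s^{(l)}$ good, and from now on we include it in their definition.

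\begin{lemma}\label{L:support}
If $(f_s^{(l)})^*(h)\neq0$, then $w^{-1}h^{-1}V=uV^-$ for some $u\in U(\p^{1-l})$.
\end{lemma}

\begin{proof}
By translation we may take $l=1$. We must show that $f'(h)=\int_{U^-}f_s^{(1)}(uh)\,du$ is supported on $P_H^-U(\o)=P_H^-J$, where $J$ is the Siegel parahoric subgroup. The group $J$ acts on $f_s^{(1)}$, and hence on $f'$, by the character $\chi\circ\det$ of its reductive quotient. Any other double coset in $P_H^-\backslash H/J$ contains a Weyl element $w'$ outside the Weyl group of $M$. The vector $f'(w')$ is fixed by the pro-unipotent radical of an Iwahori subgroup of $M$. The diagonal units act on it by $w'(\chi,\dots,\chi)$, which has an entry $\chi^{-1}\neq\chi$ on $\o^\times$. But only $(\chi,\dots,\chi)$ occurs in the Jacquet module of $\Pi$. Hence $f'(w')=0$.
\end{proof}

\subsection{A global identity}
Below, $C$ and $c$ are positive constants which depend only on $n$ and $F$, and which may change from line to line. Fix a number $A$ which is large compared with all the resulting ratios $C/c$. At the real places, choose generic discrete series so far from the walls that their $K$-finite matrix coefficients are $O(\|g\|^{-A})$; this is possible by \cite{Mil}. Together with $\tau_{v_1}$, they form a representation $\tau_0$ of $G(F_{S_0})$.

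Choose $K$-finite vectors $a,b\in\tau_0$ whose Whittaker functions satisfy $W_a(1)W_a(w)W_b(1)\neq0$. The symbol $\Phi_0$ denotes any left translate of $g\mapsto\langle\tau_0(g)a,b\rangle$. Choose a smooth $\psi_N^{-1}$-equivariant function $f_0$ on $H(F_{S_0})$, with small compact support modulo $N_H$, such that the entire functions
\[
Z_0(s)=\int_{N_H\backslash H}W_a(h)f_0(h)d(h)^s\,dh,\qquad Z_0^*(s)=\int_{N_H\backslash H}W_a(hw)f_0(h)d(h)^{1-s}\,dh
\]
are non-zero. They are bounded in vertical strips.

For $v\notin S_0\cup\{v_0\}$, fix a good section $f_{v,s}$ such that $f_{v,s}(1)$ is a non-zero scalar function of $s$ times a vector not killed by $\lambda_v$. Take $f_{v,s}=f_s^\circ$ for almost all $v$, and $f_{v_0,s}=f_s^{(l)}$. For $X>0$, define functions on $H(\A)$ by
\begin{align*}
f&=\int_{{\rm Re}(s)=B}Z_0^*(s)\,\Big(f_0d^s\otimes\bigotimes_{v\notin S_0}f_{v,s}\Big)\,e^{s^2}X^s\,ds,\\
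f^*&=\int_{{\rm Re}(s)=1-B}\gamma_0(s)Z_0(s)\,\Big(f_0d^{1-s}\otimes\bigotimes_{v\notin S_0}f_{v,s}^*\Big)\,e^{s^2}X^s\,ds .
\end{align*}
They are independent of $B\geq1$. For $t$ diagonal and $\kappa$ in the maximal compact subgroup, they vanish at $t\kappa$ unless $t_{S_0}$ lies in a fixed compact set. Moreover, uniformly in $l$,
\begin{equation}\label{E:gauge}
f(t\kappa)\ll_B d(t)^B\|t\|^C,\qquad f^*(t\kappa)\ll_B(q_{v_0}^{Cl}d(t))^B\|t\|^C .
\end{equation}

Let $\Phi=\Phi_0\otimes\Phi^{S_0}$ with $\Phi^{S_0}\in C_c^\infty(G(\A^{S_0}))$. The Poincar\'e series $\sum_{\gamma\in G(F)}\Phi(\gamma g)$ is a cusp form. Its Whittaker coefficient is
\begin{equation}\label{E:expand}
W_\Phi(g)=\sum_{\gamma\in G(F)/N(F)}\int_{N(\A)}\Phi(\gamma ng)\psi_N(n)^{-1}\,dn .
\end{equation}

\begin{lemma}\label{L:identity}
We have
\begin{equation}\label{E:identity}
\int_{N_H(\A)\backslash H(\A)}W_\Phi(h)f(h)\,dh=\int_{N_H(\A)\backslash H(\A)}W_\Phi(hw)f^*(h)\,dh .
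\end{equation}
\end{lemma}

\begin{proof}
The function $W_\Phi$ is a finite sum of Whittaker functions $W_a\otimes\bigotimes_{v\notin S_0}W_v$ of representations $\tau\in\mathcal T$ with $\tau_{S_0}=\tau_0$. For one of them, put
\[
I(s)=\prod_{v\notin S_0}Z(W_v,f_{v,s}),\qquad I^*(s)=\prod_{v\notin S_0}Z(W_v^w,f_{v,s}^*).
\]
By (\ref{E:entire}) and the hypothesis, $I(s)$ is entire of order at most one. By (\ref{E:twist}) and (\ref{E:lfe}), we have $I(s)=\gamma_0(s)I^*(s)$. For large $B$, the two sides of (\ref{E:identity}) are therefore the integrals of $Z_0(s)Z_0^*(s)I(s)e^{s^2}X^s$ over the lines ${\rm Re}(s)=B$ and ${\rm Re}(s)=1-B$. They agree by Cauchy's theorem.
\end{proof}

We now isolate the terms with $\gamma\in P(F)$. For $\beta\in C_c^\infty(P(\A^{S_0}))$ and $\Psi=\Phi_0\otimes\beta$, put
\[
D(\Psi;X)=\sum_{\gamma\in P(F)/N(F)}\int_{V(\A)}\int_{H(F_{S_0})\times P_H(\A^{S_0})}\Psi(\gamma\,{\bf n}(x)h)\,\psi(-x_n)\,f(h)\,dh\,dx,
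\]
where $dh$ is a left Haar measure. This is independent of $l$ and invariant under left translation of $\Psi$ by $P(F)$. Convergence follows from the proof of Lemma \ref{L:estimate} below.

We may assume that $\beta$ is a pure tensor. Extend it to a function $\Phi^{S_0}$ on $G(\A^{S_0})$ as follows. At almost all $v$, take the characteristic function of $G(\o_v)$. At the remaining places, let $N_P^-(\eta)$ consist of the elements of $N_P^-(F_v)$ within distance $\eta$ of $1$, and put
\begin{equation}\label{E:thin}
\Phi_v(p\bar n)={\rm vol}(U^-\cap N_P^-(\eta))^{-1}\beta_v(p)\qquad(p\in P(F_v),\ \bar n\in N_P^-(\eta)),
\end{equation}
with $\Phi_v=0$ elsewhere. An element $p\bar n$ lies in $N_PH$ only if $\bar n\in U^-$. So if $\eta$ is small enough that $f_{v,s}$ is invariant under $U^-\cap N_P^-(\eta)$, then $D(\Psi;X)$ is exactly the contribution of $\gamma\in P(F)$ to the left side of (\ref{E:identity}).

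\subsection{Concentration at rational points}
Let $T$ be a set of one or two places outside $S_0$, with $v_0\in T$. For $E\subset V(F_T)$, let $\Psi_E$ be the product of $\Psi$ with the characteristic function of $\{x(p_T)\in E\}$.

\begin{lemma}\label{L:estimate}
Fix $\Psi$, $X$ and $T$. Let $0<\epsilon\leq1\leq Y$. Let $E$ be a union of balls of radius $\epsilon$ which contains no point of $V(F)$ of height at most $Y$. Then
\[
D(\Psi_E;X)\ll\epsilon^{-C}Y^{C-cA},
\]
uniformly in $E$, $\epsilon$ and $Y$. If $\Psi$ is left translated by $g\in M(F_\infty)$ and $X$ is replaced by $X/|\det g|$, the implied constant grows at most like a power of $\|g\|$.
\end{lemma}

\begin{proof}
Write $q=q_{v_0}$. Put $R=Y^{c_1}$ and $\eta=\epsilon Y^{-C_1}$, where $c_1$ is small and $C_1$ is large in terms of $n$ and $F$. Let $l$ be the least odd positive integer with $q^l\geq R^{n+2}$. Extend $\Psi_E$ to $\Phi$, using this $\eta$ in (\ref{E:thin}) at the places of $T$ and fixed choices elsewhere. Insert (\ref{E:expand}) in (\ref{E:identity}). The argument of $\Phi$ is $g=\gamma nh$ on the left side and $g=\gamma nhw$ on the right side.

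{\bf Step 1.} We truncate both sides. The function $\Phi^{S_0}$ is $O(\eta^{-C})$, is supported in a fixed compact set, and has level $O(\eta^{-C})$. Each summand of (\ref{E:expand}) is a $\psi_N$-equivariant function of that level. So we may restrict to $h=t\kappa$ with $|t_i|_v\leq C_v$ for all $i$ and $v$, where $C_v\geq1$ and $\prod_vC_v\ll\eta^{-C}$. On this set $\|t\|\ll\eta^{-C}d(t)^{-1}$.

We also have $\sum_{\gamma\in G(F)}\|\gamma g\|^{-C}\ll\|g\|^C$. Thus the absolute integrals are $O(\eta^{-C})$, even when $\Phi_\infty(g)$ is replaced by $\|g\|^{-C}$ and (\ref{E:gauge}) is used with $B=C$. This already proves the lemma for bounded $Y$, after decreasing $\eta$ by a constant factor if necessary. Assume from now on that $Y$ is large.

Now use the bound $\Phi_\infty(g)\ll\|g\|^{-A}$, and (\ref{E:gauge}) with $B=A$. Up to an error $O(\eta^{-C}R^{C-A})$, we may restrict both sides to $\|g_\infty\|\leq R$. With the same error we may restrict the left side to $d(h)\geq R^{-1}$, and the right side to $d(h)\geq q^{-Cl}R^{-1}$. This error has the required size.

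{\bf Step 2.} On the truncated left side, only $\gamma\in P(F)$ occurs. Indeed, $\gamma V=gh^{-1}V$ has height $O(\|g\|^nd(h)^{-1})=O(R^{n+1})$. At $v_0$, we have $h\in P_HU^-(\p^l)$ and $g=p\bar n$, with $p$ in a fixed compact set and $\bar n\in N_P^-(\eta)$. Hence $\gamma V$ is within $O(q^{-l})$ of $V$ at $v_0$. If $\gamma V\neq V$, the product formula shows that its height is $\gg q^l\geq R^{n+2}$, a contradiction.

{\bf Step 3.} The truncated right side is empty. Suppose that some $\gamma$, $n$ and $h$ occur. Then $\gamma V=gw^{-1}h^{-1}V$ has height $O(R^C)$. By Lemma \ref{L:support}, at $v_0$ we have $\gamma V=p\bar nuV^-$ with $u\in U(\p^{1-l})$. The pairing of the Pl\"ucker vectors of $\bar nuV^-$ and $V$ is $1+O(\eta q^{Cl})$, which is non-zero. Therefore $\gamma V=n_\gamma V^-$ for a unique $n_\gamma\in N_P(F)$. The entries of $n_\gamma$ are polynomials in ratios of Pl\"ucker coordinates of $\gamma V$, so their height is $O(R^C)$. By the choice of $c_1$, the height of $x(n_\gamma)$ is at most $Y$.

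Since $\gamma\in n_\gamma wP(F)$ and $we=\pm e$, we have
\[
ge=n_\gamma(e+y)\quad\mbox{for some }y\in V^-(\A).
\]
The $V^-$-component of the right side is $y$. At each place of $T$ we also have $ge=p\bar ne=e+x(p)+O(\eta)$. Hence $y=O(\eta)$ there, and
\[
x(p)=x(n_\gamma)+O(R^C\eta).
\]
The error is smaller than $\epsilon$, and $x(p_T)\in E$. Thus $x(n_\gamma)\in E$, contrary to the assumption on $E$.

The estimate now follows from (\ref{E:identity}). The data $\Phi_\infty$ and $X$ enter only through the constants in $\Phi_\infty(g)\ll\|g\|^{-A}$ and in (\ref{E:gauge}). This gives the last assertion.
\end{proof}

Take $T=\{v_0\}$, and let $B(x,\epsilon)\subset V(F_{v_0})$ be the ball of radius $\epsilon$ about $x$. Let $x\in V(F)$ have height at most $\epsilon^{-1/4}$. Every other rational point of $B(x,\epsilon)$ then has height $\gg\epsilon^{-1/2}$. Apply Lemma \ref{L:estimate} to the successive shells around $x$. We find that the limit
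\[
D_x(\Psi;X)=\lim_{\epsilon\to0}D(\Psi_{B(x,\epsilon)};X)
\]
exists, and that, uniformly in such $x$,
\begin{equation}\label{E:rate}
D(\Psi_{B(x,\epsilon)};X)=D_x(\Psi;X)+O(\epsilon^{cA-C}).
\end{equation}
For the same reason, the limit is independent of the norm defining the balls. Hence left translation by $P(F)$ permutes the $D_x$ transitively, and $D_0$ is invariant under $M(F)$.

\begin{lemma}\label{L:nonzero}
There are $\Psi$ and $X$ with $D_0(\Psi;X)\neq0$.
\end{lemma}

\begin{proof}
Suppose not. Then all the $D_x$ vanish identically. There are $O(Y^C)$ rational points of height at most $Y$, and for large $Y$ the balls of radius $Y^{-4}$ around them are disjoint. Apply (\ref{E:rate}) to these balls and Lemma \ref{L:estimate} to the complement of their union. This gives $D(\Psi;X)\ll Y^{C-cA}$, so $D$ vanishes identically. We show that this is false.

Index the sum defining $D$ by $m\in M(F)/N_M(F)$. Inside the integral over $s$, each term is a product of local factors. Take $\Phi_0(g)=\langle\tau_0(g)a,b\rangle$. For $v\neq v_0$, take $\beta_v$ to be the characteristic function of a sufficiently small compact open subgroup, equal to $P(\o_v)$ for almost all $v$. For $m=1$, the factor at $S_0$ is a non-zero multiple of $\overline{W_b(1)}Z_0(s)$, and the factor at $v\notin S_0\cup\{v_0\}$ is a non-zero multiple of $\lambda_v(f_{v,s}(1))$.

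At $v_0$, take $\beta_{v_0}({\bf n}(x)p)=\alpha(x)\beta'(p)$, with $\beta'$ supported on $d(p)=1$. Apart from a fixed polynomial in $q_{v_0}^{-s}$ and a power of $|\det m|_{v_0}$, the local factor is
\[
\hat\alpha(e_n^*\circ m^{-1})\,\lambda_{v_0}(\Pi_{v_0}(m^{-1})\xi').
\]
Here $e_n^*(x)=x_n$, and $\xi'=\Pi_{v_0}(\beta')\xi$ can be any vector, because $\Pi_{v_0}$ is irreducible under ${\rm SL}_n(F_{v_0})$. The Kirillov model contains all smooth functions of compact support modulo $N_M$. Choose first $\xi'$, and then $\hat\alpha$ as the characteristic function of a small neighborhood of $e_n^*$. In this way the local factor can be made bounded by $1$, equal to $1$ at $m=1$, and supported in $K'N_M(F_{v_0})$ for an arbitrarily small compact open subgroup $K'$.

Let $K'$ shrink. Any one of these factors dominates all sufficiently late ones, so by dominated convergence $D$ tends to its term with $m=1$. That term is the integral of a non-zero holomorphic function of $s$ against $e^{s^2}X^s$. By Fourier inversion it is non-zero for some $X$.
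\end{proof}

\subsection{Proof of Proposition \ref{P:converse}}
Choose $\Psi$ and $X$ as in Lemma \ref{L:nonzero}. For $g\in M(\A)$, write $L_g\Psi(y)=\Psi(g^{-1}y)$ and put
\[
\Theta(g)=|\det g|^{1-n/2}D_0(L_g\Psi;X/|\det g|).
\]
This is a non-zero function on $\GL_n(F)\backslash\GL_n(\A)$, right invariant under a compact open subgroup of the finite adelic group. By the uniformity in Lemma \ref{L:estimate}, it is continuous and of moderate growth.

Let $v\notin S_0\cup\{v_0\}$. We claim that the right $\GL_n(F_v)$-translates of $\Theta$ span a $\Pi_v$-isotypic representation. Suppose first that a function $\beta_v$ vanishes on $P_H(F_v)$. Then $x({\rm supp}\,\beta_v)$ is a compact open set which does not contain $0$. The set $B(0,\epsilon)\times x({\rm supp}\,\beta_v)$ therefore contains no rational point of height less than $\epsilon^{-1}$. Lemma \ref{L:estimate} with $T=\{v_0,v\}$ shows that $D_0$ vanishes on every test function with component $\beta_v$. So $D_0$ depends on $\beta_v$ only through its restriction to $P_H(F_v)$.

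In any finite linear combination, we may thus replace each $\beta_v$ by the function ${\bf n}(x)p\mapsto\alpha(x)\beta_v(p)$, with one fixed $\alpha$ satisfying $\alpha(0)=1$. Then $\beta_v$ enters $D$ only through the vector
\[
\int_{P_H(F_v)}\beta_v(p)f_{v,s}(p)\,dp\in\Pi_v .
\]
As $s$ varies, these vectors span a finite-dimensional space. Left translation by $g\in M(F_v)$ acts on them by $|\det g|^{s+n/2-1}\Pi_v(g)$, and the scalar is cancelled by the normalizations in the definition of $\Theta$. Hence an element of the group ring of $M(F_v)$ which kills this finite-dimensional space also kills $\Theta$. This proves the claim.

After convolution at the real places, we may assume that $\Theta$ is smooth and of uniform moderate growth. Let $Q\subset\GL_n$ be a standard parabolic subgroup which is minimal among those with non-zero constant term $\Theta_Q$. A right translate of $\Theta_Q$ restricts to a non-zero cuspidal function $\Theta'$ on the Levi subgroup $M_Q(\A)$. For $v\notin S_0\cup\{v_0\}$, it generates under $M_Q(F_v)$ a subquotient of a finite sum of Jacquet modules of $\Pi_v$. In particular it is finite under $Z_Q(F_v)$, where $Z_Q$ is the center of $M_Q$.

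The quotient of $Z_Q(\A)$ by $Z_Q(F)$ and by a compact open subgroup of its finite part is an abelian Lie group with finitely many components. By weak approximation, finitely many of the groups $Z_Q(F_v)$ generate a dense subgroup of it. So $\Theta'$ is $Z_Q(\A)$-finite, and we may replace it by an eigenfunction. This is a rapidly decreasing cuspidal function modulo the center. It has non-zero projection to some cuspidal representation $\pi_1\otimes\cdots\otimes\pi_m$ of $M_Q(\A)$. With the usual modulus normalization, the local component at $v$ is a subquotient of the Jacquet module of $\Pi_v$.

Thus $\pi=\pi_1\boxplus\cdots\boxplus\pi_m$ has component $\Pi_v$ for almost all $v$. The $\pi_i$ are unitary, since their Satake parameters have absolute value one. If $\pi$ is cuspidal, then $m=1$ by \cite{JS}. In that case $Q=\GL_n$ and $\pi_v\simeq\Pi_v$ for every $v\notin S_0\cup\{v_0\}$.\qed

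\section{Solvable Artin representations}\label{S:artin}

We prove Theorem \ref{T:3}. Let $v_1$ be a finite place of $F$ which splits completely in $L$, and define $\mathcal T$ as in \S\,\ref{SS:prelim}, in any rank.

\begin{lemma}\label{L:bc}
Let $F\subset K\subset L$, let $\mu$ be a Hecke character of $K$ of finite order, and let $\tau\in\mathcal T$. Then $L^{S_0}(s,\sigma\times\Ind_K^F\mu)$ is entire of order at most one and satisfies (\ref{E:twist}).
\end{lemma}

\begin{proof}
The $\ell$-adic representation of $\sigma$ is irreducible at $v_1$, for $v_1\nmid\ell$, so it stays irreducible over $L$. By \cite[Lemma 2.2.2]{BLGGT}, a polarized representation which stays irreducible over a solvable Galois totally real extension is automorphic if and only if its restriction is automorphic. Apply this first to $L/F$ and then to $L/K$. We obtain a regular algebraic cuspidal representation $\sigma_K$ over $K$ whose Galois representation is the restriction of that of $\sigma$.

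By local-global compatibility \cite{Car}, applied with two primes $\ell$, the parameters of $\sigma_K$ at finite places are the restrictions of those of $\sigma$. The same holds at real places, since in even rank the parameters there are determined by the Hodge--Tate weights. The lemma follows from the Godement--Jacquet theory for $\sigma_K\otimes\mu$ and the inductivity of local factors. The Langlands constants of $K/F$ cancel because their product is $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:3}]
We may assume $n\geq2$. For any Artin representation, the condition at $v_0$ in Proposition \ref{P:converse} can be met by twisting. Indeed, choose an odd place $v_0$ with $q_{v_0}>3$ at which the representation is trivial, and twist by a Hecke character of finite order with suitable restriction to $\o_{v_0}^\times$. The class of representations $\Ind_K^F\mu$ in Lemma \ref{L:bc} is stable under such twists. By Proposition \ref{P:converse}, each of them matches an isobaric sum of unitary cuspidal representations at almost all places.

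By Brauer's theorem, $\rho$ is an integral combination of such representations. So the Frobenius eigenvalues of $\rho$ are, as virtual multisets, those of $\sum_im_i\pi_i$. Here the $\pi_i$ are distinct cuspidal representations whose Satake parameters are roots of unity. Compare the orders at $s=1$ of the Artin and Rankin--Selberg $L$-functions of the tensor product with the dual. By \cite{JS} this gives $\sum_im_i^2=1$. Since $n>0$, the representation $\rho$ matches a single cuspidal $\pi$ at almost all places.

By Brauer's theorem and Lemma \ref{L:bc}, the function $L^{S_0}(s,\sigma\times\rho)$ is meromorphic of order at most one and satisfies (\ref{E:twist}). Up to finitely many tempered Euler factors, it equals a partial Rankin--Selberg $L$-function of $\sigma\times\pi$, which is entire because $2n\neq n$. So it is holomorphic for ${\rm Re}(s)>0$. The same is true for $\rho^\vee$, and (\ref{E:twist}) shows that it is entire. All of this applies to the twists of $\rho$ by characters of finite order. A second application of Proposition \ref{P:converse} shows that $\pi_v$ has parameter $\rho_v$ at all finite $v\neq v_0,v_1$. Varying $v_0$ and $v_1$, we obtain this at all finite places.

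Finally, compare the functional equations of $\pi\otimes\mu$ and $\rho\otimes\mu$, for $\mu$ of finite order. The products of the archimedean gamma factors agree. The $L$-factors of unitary generic representations have no poles for ${\rm Re}(s)\geq1/2$, so the products of the archimedean $L$-factors have the same poles. On the Artin side, only $\Gamma_\R(s)$ and $\Gamma_\R(s+1)$ occur. An irreducible two-dimensional summand of the parameter of $\pi_v$ would contribute $\Gamma_\R(s+t)\Gamma_\R(s+t+1)$ with ${\rm Re}(t)>0$, which is impossible. In the same way, every one-dimensional summand is trivial or the sign character. Changing the sign of $\mu$ at one real place at a time shows that the multiplicities are those of $\rho_v$.
\end{proof}

\section{Proof of main results}

\subsection{Proof of Theorem \ref{T:1}}
Put $c_v=\gamma'_v/\gamma_v$. Then $c_v$ is continuous, it equals $1$ on unramified representations for almost all $v$, and $\prod_vc_v(\pi_v)=1$ for $\pi\in\mathcal A$. In the situation of Lemma \ref{L:glob}, with $S$ large, we get
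\[
\prod_{v\in S}c_v(\pi_v)=\lim_{j\to\infty}\prod_{v\in S}c_v(\Pi_{j,v})=\lim_{j\to\infty}c_{u_j}(\theta_j)^{-1}.
\]
The right side is independent of $\pi_S$. Every unitary character of $Z(F_v)$ is the central character of a tempered member of $X_v$, namely a constituent of a unitary principal series. Varying $\pi_S$ at one place, we find that $c_v(\pi)=c_v(\pi')$ whenever $\pi$ and $\pi'$ are tempered and have the same central character, provided this character extends to $Z(F)\backslash Z(\A)$.

The characters which extend are dense, because $Z(F_v)$ injects into $Z(F)\backslash Z(\A)$. Any small deformation of a central character is obtained by twisting with a unitary character of $G(F_v)$ close to $1$. By continuity, the proviso can be dropped, and $c_v$ is a continuous function of the central character on tempered representations.

For almost all $v$, this function equals $1$ on unramified characters. Indeed, the spherical constituent of an unramified unitary principal series is generic, by the Casselman--Shalika formula. The displayed limit also gives $\prod_vc_v(\omega_v)=1$ for every $\omega$: the representation $\theta_j$ is tempered with unramified central character, so $c_{u_j}(\theta_j)=1$ for large $j$. The theorem now follows from Lemma \ref{L:abelian}, with $\kappa_v=c_v(1)$.\qed

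\subsection{Proof of Theorem \ref{T:2}}
We proceed in four steps.

{\bf Step 1.} We normalize $\gamma$. Let $F$ be a number field, let $\iota$ be given over $F$, and let $T$ be the diagonal torus of $G_\iota$. A unitary character $\chi$ of $T(F)\backslash T(\A)$ defines an isobaric representation $\pi(\chi)$. Its $L$-function for $r$ is that of a representation of the global Weil group, so it satisfies the functional equation with Artin factors \cite{Tate}. Apply Lemma \ref{L:abelian} to $T$. We obtain $z\in T(F)$ and $\kappa'_v$ with product $1$ such that
\begin{equation}\label{E:ps}
\gamma_v(s,\pi(\chi_v))=\kappa'_v(s)\chi_v(z)\,\gamma(s,r\circ\phi_{\pi(\chi_v)},\psi_v)
\end{equation}
for all $v$ and all unitary $\chi_v$. At a place where $G_\iota$ splits, $\pi(\chi_v)$ is unchanged when the Weyl group acts on $\chi_v$. So $z$ is invariant under the Weyl group, and hence central.

Every local pair $(k,\iota)$ is a completion of a global one. Thus there are $\kappa$ and a central $z$, necessarily unique, such that
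\[
\delta(\pi)=\frac{\gamma(s,\pi)}{\kappa(s)\,\omega_\pi(z)\,\gamma(s,r\circ\phi_\pi,\psi)}
\]
equals $1$ on the unitary principal series. Changing $\psi$ multiplies the Artin factor by a factor of the form $\kappa(s)\omega_\pi(z)$. So $\delta$ depends only on $(k,\iota,\pi)$, and we also write it as $\delta(\phi_\pi)$. We must show that $\delta=1$.

Let $\rho:W_F\to\mathcal G$ correspond at all places to a representation $\pi$ as in hypothesis (2). Compare the two functional equations of $L(s,\pi,r)$ and use (\ref{E:ps}). We obtain
\begin{equation}\label{E:delta}
\prod_v\delta(\rho_v)=1 .
\end{equation}

{\bf Step 2.} Let $k$ be non-archimedean and let $\phi:\Gal(\bar k/k)\to\mathcal G$ have finite image. We claim that for every finite extension $k'/k$,
\begin{equation}\label{E:degree}
\delta(\phi|_{k'})=\delta(\phi)^{[k':k]} .
\end{equation}
Let $\tilde k$ be the splitting field of $\phi$. There is a Galois extension $L/F$ of totally real fields with a place $v$ of $F$ such that $F_v=k$ and $L\otimes_Fk=\tilde k$. To construct it, use Krasner's lemma to find a totally real Galois extension with completion $\tilde k/k$, and replace the base by the decomposition field. Then $\Gal(L/F)=\Gal(\tilde k/k)$ is solvable, and $\phi$ becomes a homomorphism $\rho:\Gal(L/F)\to\mathcal G$.

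For a totally real extension $F'/F$, the restriction $\rho|_{F'}$ corresponds to a tuple of representations of subgroups of $\Gal(LF'/F')$. Theorem \ref{T:3} applies to all their irreducible constituents. Hence (\ref{E:delta}) holds for $\rho|_{F'}$. Only places above the set $\Sigma$ of ramified places of $L/F$ contribute, since the other components are unitary principal series.

Let $d=[k':k]$. By weak approximation and Krasner's lemma, there are totally real extensions $F'$ and $F''$ of degree $d$, both totally split above $\Sigma\setminus\{v\}$, with
\[
F'\otimes_Fk=k',\qquad F''\otimes_Fk=k^d .
\]
The quotient of the product formulas over $F'$ and $F''$ is (\ref{E:degree}).

{\bf Step 3.} Suppose that the image of $\phi$ is an $\ell$-group for some prime $\ell$. We show that $\delta(\phi)=1$. Use $L/F$ as in Step 2 to globalize $\iota$. Each factor of $G_\iota$ is a Weil restriction from a totally real field $E\subset L$ with a single place above $v$, which we also call $v$. Each irreducible constituent of the corresponding representation of $\Gal(\bar k/E_v)$ is induced from a character $\mu$ of a field $k_1$. Moreover, $k_1/E_v$ is a tower of cyclic extensions of degree $\ell$.

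By the Grunwald--Wang theorem, this tower is the completion of a tower $E=K_0\subset\cdots\subset K_m=K$ of cyclic extensions of degree $\ell$. We may require $K_{i+1}/K_i$ to split at the real places, and above every place $u\neq v$ of $E$ which divides $\ell$ or ramifies in $K_i$.

Let $u\neq v$ be a finite place of $E$. A completion of $K$ above $u$ is either unramified, or tamely ramified with ramification index $\ell$ and residue degree a power of $\ell$. In the second case $q_u^{\ell^a}\equiv1\pmod\ell$ for some $a$, and hence $q_u\equiv1\pmod\ell$. The completion then lies in the compositum of an unramified extension and a Kummer extension of $E_u$. In both cases it is abelian over $E_u$.

The product of the unit groups at the finite places embeds as a compact subgroup of the idele class group of $K$. Extend a character from this subgroup and multiply by a suitable $|\cdot|^{it}$. We obtain a unitary Hecke character $\tilde\mu$ with component $\mu$ above $v$, unramified at all other finite places. Then $\Ind_K^E\tilde\mu$ is a sum of unitary characters at every place other than $v$. By cyclic automorphic induction (\cite{AC}, \cite{Hen12}, \cite[Lemma VII.2.6]{HT}), it corresponds at all places to an isobaric sum of unitary cuspidal representations.

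Doing this for every constituent gives a global parameter with component $\phi$ at $v$ and unitary principal series elsewhere. By (\ref{E:delta}), $\delta(\phi)=1$.

{\bf Step 4.} Let $\phi$ have finite image. For each prime $\ell$, let $k_\ell$ be the fixed field of a Sylow $\ell$-subgroup of $\Gal(\tilde k/k)$. Steps 2 and 3 give $\delta(\phi)^{[k_\ell:k]}=1$. The degrees $[k_\ell:k]$ have no common prime factor, so $\delta(\phi)=1$.

Finally, consider the unramified twists $\sigma_\lambda$ of a supercuspidal representation of a Levi subgroup. Those whose parameter has finite image are dense among the unitary ones. The Artin gamma factor is meromorphic in $(s,\lambda)$ and depends only on the supercuspidal support. By hypothesis (1), the identity $\delta=1$ extends to the generic constituent for every $\lambda$. This proves the theorem.\qed

\subsection{Proof of Corollary \ref{C:1}}
These factors arise from maximal Levi subgroups of split groups of types $D$ and $E$; see \cite{Kim}. Use the standard additive characters. We apply Theorem \ref{T:2} with $\Gamma=1$. By the multiplicativity in \cite[Theorem 3.5]{Sha90}, the factor of an induced representation is a product of Langlands--Shahidi factors of the inducing data. This gives hypothesis (1). Together with the functional equation for cuspidal data in the same theorem, it gives hypothesis (2).

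For principal series, multiplicativity expresses the factor as a product of Tate factors, and this product is the Artin factor. Hence $\kappa=1$ and $z=1$. The two sides depend on $\psi$ in the same way, so they agree for every $\psi$. For tempered $\pi$, the $L$-factor on each side is determined by the zeros of the $\gamma$-factor, and the two together determine the $\varepsilon$-factor.\qed

\begin{thebibliography}{CKPSS04}

\bibitem[AC89]{AC} J.~Arthur and L.~Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, 1989.

\bibitem[BLGGT14]{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor, Potential automorphy and change of weight, \emph{Ann. of Math.} 179 (2014).

\bibitem[BP21a]{BP1} R.~Beuzart-Plessis, Archimedean theory and $\epsilon$-factors for the Asai Rankin--Selberg integrals, in \emph{Relative trace formulas}, Springer, 2021.

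\bibitem[BP21b]{BP2} R.~Beuzart-Plessis, Plancherel formula for $\GL_n(F)\backslash\GL_n(E)$ and applications to the Ichino--Ikeda and formal degree conjectures for unitary groups, \emph{Invent. Math.} 225 (2021).

\bibitem[Car12]{Car} A.~Caraiani, Local-global compatibility and the action of monodromy on nearby cycles, \emph{Duke Math. J.} 161 (2012).

\bibitem[Che19]{Chen} S.-Y.~Chen, Gamma factors for the Asai cube representation, arXiv preprint, April 2019.

\bibitem[Chg21]{Cheng} Y.~Cheng, Rankin--Selberg integrals for $\SO_{2n+1}\times\GL_r$ attached to newforms and oldforms, arXiv:2106.12267.

\bibitem[Chv51]{Chev} C.~Chevalley, Deux th\'eor\`emes d'arithm\'etique, \emph{J. Math. Soc. Japan} 3 (1951).

\bibitem[CKPSS04]{CKPSS} J.~Cogdell, H.~Kim, I.~Piatetski-Shapiro and F.~Shahidi, Functoriality for the classical groups, \emph{Publ. Math. IH\'ES} 99 (2004).

\bibitem[CST17]{CST} J.~Cogdell, F.~Shahidi and T.-L.~Tsai, Local Langlands correspondence for $\GL_n$ and the exterior and symmetric square $\varepsilon$-factors, \emph{Duke Math. J.} 166 (2017).

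\bibitem[DS26]{DS} T.~Deng and D.~She, Stability of the exterior cube $\gamma$-factors for $\GL(6)$, arXiv:2606.28091.

\bibitem[GL17]{GL} A.~Genestier and V.~Lafforgue, Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale, arXiv:1709.00978.

\bibitem[GPSR87]{GPSR} S.~Gelbart, I.~Piatetski-Shapiro and S.~Rallis, \emph{Explicit constructions of automorphic $L$-functions}, Lecture Notes in Math. 1254, 1987.

\bibitem[Har98]{Har} M.~Harris, The local Langlands conjecture for $\GL(n)$ over a $p$-adic field, $n<p$, \emph{Invent. Math.} 134 (1998).

\bibitem[Hen10]{Hen10} G.~Henniart, Correspondance de Langlands et fonctions $L$ des carr\'es ext\'erieur et sym\'etrique, \emph{Int. Math. Res. Not.} (2010).

\bibitem[Hen12]{Hen12} G.~Henniart, Induction automorphe globale pour les corps de nombres, \emph{Bull. Soc. Math. France} 140 (2012).

\bibitem[Hen23]{Hen23} G.~Henniart, Correspondance de Langlands et facteurs $\varepsilon$ des carr\'es ext\'erieur et sym\'etrique, \emph{Ann. Fac. Sci. Toulouse Math.} 32 (2023).

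\bibitem[HL17]{HL} G.~Henniart and L.~Lomel\'i, Asai cube $L$-functions and the local Langlands correspondence, arXiv:1701.01516.

\bibitem[HT01]{HT} M.~Harris and R.~Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Stud. 151, 2001.

\bibitem[ILM17]{ILM} A.~Ichino, E.~Lapid and Z.~Mao, On the formal degrees of square-integrable representations of odd special orthogonal and metaplectic groups, \emph{Duke Math. J.} 166 (2017).

\bibitem[JS81]{JS} H.~Jacquet and J.~Shalika, On Euler products and the classification of automorphic representations I, II, \emph{Amer. J. Math.} 103 (1981).

\bibitem[JiS03]{JiSo1} D.~Jiang and D.~Soudry, The local converse theorem for $\SO(2n+1)$ and applications, \emph{Ann. of Math.} 157 (2003).

\bibitem[JiS04]{JiSo2} D.~Jiang and D.~Soudry, Generic representations and local Langlands reciprocity law for $p$-adic $\SO_{2n+1}$, in \emph{Contributions to automorphic forms, geometry, and number theory}, Johns Hopkins Univ. Press, 2004.

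\bibitem[Kap15]{Kap} E.~Kaplan, Complementary results on the Rankin--Selberg gamma factors of classical groups, \emph{J. Number Theory} 146 (2015).

\bibitem[Kim05]{Kim} H.~Kim, On local $L$-functions and normalized intertwining operators, \emph{Canad. J. Math.} 57 (2005).

\bibitem[Liu26]{Liu} B.~Liu, Two alternative proofs of Artin holomorphy and the extended Riemann hypothesis, with applications, preprint 2612.28560, 2026.

\bibitem[Mil77]{Mil} D.~Mili\v ci\'c, Asymptotic behavior of matrix coefficients of the discrete series, \emph{Duke Math. J.} 44 (1977).

\bibitem[Sha90]{Sha90} F.~Shahidi, A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups, \emph{Ann. of Math.} 132 (1990).

\bibitem[Sha12]{Sha12} F.~Shahidi, On equality of arithmetic and analytic factors through local Langlands correspondence, \emph{Pacific J. Math.} 260 (2012).

\bibitem[Shn18]{Shank} D.~Shankman, Local Langlands correspondence for Asai $L$-functions and $\epsilon$-factors, arXiv:1810.11852.

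\bibitem[Sou93]{Sou1} D.~Soudry, Rankin--Selberg convolutions for $\SO_{2l+1}\times\GL_n$: local theory, \emph{Mem. Amer. Math. Soc.} 105 (1993), no.~500.

\bibitem[Sou00]{Sou2} D.~Soudry, Full multiplicativity of gamma factors for $\SO_{2l+1}\times\GL_n$, \emph{Israel J. Math.} 120 (2000).

\bibitem[Tat79]{Tate} J.~Tate, Number theoretic background, \emph{Proc. Sympos. Pure Math.} 33, Part 2, 1979.

\bibitem[Ven02]{Ven} A.~Venkatesh, \emph{Limiting forms of the trace formula}, Ph.D. thesis, Princeton University, 2002.

\bibitem[Wan26]{Wang} J.~Wang, Strong Artin conjecture for generalized octahedral representations in $\GL_3$, arXiv:2609.38231.

\end{thebibliography}
\end{document}
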